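\documentclass[a4paper,11pt]{article}

\usepackage{amsthm, amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\m}{{\rm m}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\up}{{\uparrow\uparrow}}

\title{The number of $p$-adic roots of a fewnomial\\ of given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K/\Qp$ be a finite extension and let $1\le t\le d$. We prove that the
largest number of roots in $K^\ast$ of a polynomial with at most $t+1$ terms
and degree at most $d$ has order of magnitude
$t\min\{t,\,1+\log^*(d/t)\}$, where $\log^*$ is the iterated logarithm. This
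holds with or without multiplicities, for every $p$, and with constants that
depend only on $K$. If $K$ has ramification index $e$ and a residue field of
$q$ elements, and $p>t+e$, we replace the bound $(t^2-t+1)(q-1)$ of
Avenda\~no and Krick by
$(q-1)\,t\min\{(t+1)/2,\ 2\log^*(d/t)+O_e(1)\}$.
\end{abstract}

\section{Introduction}\label{sec-intro}

\begin{defn}\label{def-B}
Let $K$ be a field and let $1\le t\le d$ be integers. Consider the non-zero
polynomials in $K[x]$ with at most $t+1$ terms and degree at most $d$. We
write $B_1(t,d,K)$ for their largest number of distinct roots in $K^\ast$,
and $B_\m(t,d,K)$ for the same number when multiplicities are counted. The
suprema over $d$ are $B_1(t,K)$ and $B_\m(t,K)$.
\end{defn}

Over the real numbers the degree hardly matters: Descartes' bound $2t$ is
already reached for $d=2t$.

\bigskip

From now on $K$ is a finite extension of $\Qp$ with ramification index $e$
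and a residue field of $q$ elements. Its valuation $v$ is normalized by
$v(K^\ast)=\Z$. H.W.~Lenstra \cite[Prop.~7.2]{Lenstra} proved that
$B_\m(t,K)=O_K(t^2\log(t+1))$. M.~Avenda\~no and T.~Krick
\cite[Thms.~1.4 and~1.6]{AK} obtained
\begin{equation}\label{eq-AK}
\begin{aligned}
B_\m(t,K)&\le (t^2-t+1)(q-1) &&\mbox{for } p>t+e,\\
B_1(t,K)&\ge (2t-1)(q-1) &&\mbox{for odd } p,
\end{aligned}
\end{equation}
and asked whether the true growth in $t$ is linear or quadratic. These and
related bounds are surveyed in \cite[Sec.~1]{PR}.

\bigskip

We show that the answer is governed by the degree, and we find the order of
growth for all $t$ and $d$. Set $T_0=1$ and $T_{i+1}=2^{T_i}$. For $x\ge0$,
let $\log^*x$ be the least $i\ge 0$ with $x\le T_i$. For instance,
$\log^*x\le5$ for all $x\le 2^{65536}$.

\begin{thm}\label{thm-main}
For every finite extension $K/\Qp$ there are constants $c_1,c_2>0$ such that,
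for all $1\le t\le d$ and with $h=\log^*(d/t)$,
$$c_1\,t\min\{t,1+h\}\ \le\ B_1(t,d,K)\ \le\ B_\m(t,d,K)\ \le\
c_2\,t\min\{t,1+h\}.$$
\end{thm}

So the number of roots is linear in $t$ up to an iterated logarithm of the
degree, and that factor can not be removed. A polynomial whose exponents have
$t^{O(1)}$ binary digits has only $O_K(t(1+\log^*t))$ roots in $K^\ast$.
Quadratically many roots do occur, but only when the degree is at least a
tower of exponentials of height proportional to $t$.

\bigskip

The upper bound has a more precise form, in which two other quantities can
take the place of the degree. For $f=\sum_{\alpha\in S}a_\alpha x^\alpha$ with
$\#S\ge2$ and all $a_\alpha\in K^\ast$, set
$$V(f)=\max_{\alpha,\beta\in S}v(a_\alpha/a_\beta),\qquad
X(f)=\max_{\alpha,\beta\in S,\ \alpha\ne\beta}v(\alpha-\beta).$$
We also set $\kappa=(q-1)\,q^{\lfloor e/(p-1)\rfloor}$.

\begin{thm}\label{thm-upper}
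Let $f\in K[x]$ have at least $2$ and at most $t+1$ terms, and degree at most
$d$. Let $N$ be its number of roots in $K^\ast$, counted with multiplicities,
and put
$$\delta=\min\Big\{\frac dt,\ \frac{V(f)}t,\ X(f)\Big\},\qquad
\ell=\min\Big\{\frac{t+1}2,\ 2\log^*\delta+4000\,e^3\Big\}.$$
\begin{description}
\item[(a)] If $p>t+e$, then $N\le (q-1)\,t\,\ell$.
\item[(b)] For every $p$, we have
$N\le\kappa\,t\,\big(\ell+e(p-1)\log_2(1+\ell)\big)$.
\end{description}
\end{thm}

Part {\bf (a)} has the same hypothesis as the upper bound in~(\ref{eq-AK}),
and it is strictly stronger for every $t\ge3$ and every $d$. The constant
$4000\,e^3$ has not been optimized. If $f$ has integer coefficients of absolute
value at most $H$, then $V(f)\le e\log_2H$, so $N=O_K(t(1+\log^*H))$ whatever
the degree.

\bigskip

Lenstra used his local estimate to bound the number of factors of small degree
of a fewnomial over a number field, again by a quantity of order $t^2\log t$.
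His deduction now gives the following.

\begin{cor}\label{cor-nf}
For every $n\ge1$ there is a constant $C_n$ with the following property. Let
$L$ be a number field, let $1\le t\le d$, and let $f\in L[x]$ be non-zero,
with at most $t+1$ terms and degree at most $d$. Then $f$ has at most
$C_n\,t\,(1+\log^*(d/t))$ roots $r\ne0$ with $[L(r):\Q]\le n$, counted with
multiplicities.
\end{cor}

The lower bound in Theorem~\ref{thm-main} comes from polynomials with rational
coefficients. Let $w$ be the number of roots of unity in $K$.

\begin{thm}\label{thm-lower}
There is a positive integer $c_K$ with the following property. Assume that
$1\le n\le t\le d$ and $n+\log^*n+c_K\le\log^*(d/t)$, and let $s$ be the
remainder of $t$ modulo $n$. Then
$$B_1(t,d,K)\ \ge\ \frac w2\,\big((n+1)\,t-s(n-s)\big).$$
\end{thm}

If $e<p-1$, then $w=\kappa=q-1$. Taking $n=t$, we see that
Theorem~\ref{thm-upper}{\bf (a)} is attained once $d$ is large enough. Over
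$\Qp$ we can say how large, up to four levels of exponentiation. Write
$p\up0=1$ and $p\up(i+1)=p^{\,p\up i}$.

\begin{thm}\label{thm-tower}
Let $t\ge1$ and $p>t+1$. The least $d$ such that
$B_\m(t,d,\Qp)=(p-1)\,t(t+1)/2$ satisfies
$$p\up(t-1)\ \le\ d\ \le\ p\up(t+3).$$
The same holds for $B_1$.
\end{thm}

The bounds of \cite{Lenstra} and \cite{AK} count the roots one segment of the
Newton polygon at a time, and allow all the terms of $f$ to contribute to each
segment. Our main step, Lemma~\ref{lem-local}, shows instead that a segment
carrying many roots in one small disc must have many exponents within a
distance that is logarithmic in its length. A covering argument, given in
Section~\ref{sec-intervals}, then shows that an average exponent is used by at
most $2\log^*(d/t)+O_e(1)$ segments.

Several tools are older. Counting the $p$-adic zeros of an exponential sum
through its Taylor coefficients is classical, see for instance \cite{Robba}.
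The linear form of Definition~\ref{def-index} underlies Lenstra's proof, and
removing terms with a polynomial in the exponents goes back to Laguerre's proof
of Descartes' rule. The idea of gaining roots by a $p$-adic choice of the
exponents comes from \cite[Sec.~4]{AK}. Lemma~\ref{lem-glue} is Viro's
patchworking in one variable; compare \cite{PR}.

\bigskip

We do not determine the leading constant. For fixed $K$, when both
$h=\log^*(d/t)$ and $t/h$ tend to infinity, Theorems~\ref{thm-upper}
and~\ref{thm-lower} give
$$\Big(\frac w2-o(1)\Big)\,t\,h\ \le\ B_1(t,d,K)\ \le\ B_\m(t,d,K)\ \le\
(2\kappa+o(1))\,t\,h.$$
The two sides differ by a factor of $4$ when $e<p-1$ and when $K=\Q_2$. We
expect the left side to be the truth, but we have no proof.

\section{Families of intervals}\label{sec-intervals}

This section is purely combinatorial. We write $|E|$ for the length of an
interval $E$.

\begin{defn}\label{def-adm}
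Let $S\subset\R$ have at most $t+1$ elements. A finite family
$(E_m,k_m,R_m)_{m\in I}$ is {\em admissible} on $S$ if
\begin{itemize}
\item the $E_m$ are closed intervals with endpoints in $S$ and pairwise
disjoint interiors,
\item the $k_m$ are integers with $1\le k_m\le|E_m|$,
\item $R_m\ge0$, and the interval $Z_m=\{x\in\R:\dist(x,E_m)\le R_m\}$ contains
at least $k_m+1$ points of $S$.
\end{itemize}
We set $g_m=|E_m|/k_m\ge1$ and $n_m=\#(S\cap E_m)-1$. For $J\subset I$ we set
$k(J)=\sum_{m\in J}k_m$ and $n(J)=\sum_{m\in J}n_m$.
\end{defn}

Fix an admissible family. The number $n_m$ counts the gaps between consecutive
points of $S$ that lie in $E_m$, so $n(I)\le t$.

\begin{lemma}\label{lem-class}
Let $J\subset I$, $Y>0$ and $0<\varepsilon\le1/4$. Assume that $g_m\ge Y$ and
$R_m\le\varepsilon Yk_m$ for all $m\in J$. Then
$$k(J)\le6t\quad\mbox{ and }\quad k(J)\le n(J)+(2+12\varepsilon)\,t.$$
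\end{lemma}
\begin{proof}
Let $l_m$ and $r_m$ be the numbers of points of $S\cap Z_m$ that lie strictly
to the left and strictly to the right of $E_m$. Since $k_m\le n_m+l_m+r_m$, we
have
\begin{equation}\label{eq-split}
k_m\le n_m+\min\{k_m,l_m\}+\min\{k_m,r_m\}.
\end{equation}

Let $u_m$ be the right endpoint of $E_m$. Go through the intervals indexed by
$J$ from left to right, and keep the first one. If $E_m$ is the last interval
kept so far, discard the current interval $E_{m'}$ when $u_{m'}\le u_m+R_m$,
and keep it otherwise.

For the kept indices, the sets $(u_m,u_m+R_m]$ are pairwise disjoint and miss
the least point of $S$. So the corresponding $r_m$ add up to at most $t$. The
intervals discarded because of $E_m$ lie in $[u_m,u_m+R_m]$ and have disjoint
interiors. Since $k_{m'}\le|E_{m'}|/Y$, their numbers $k_{m'}$ add up to at
most $R_m/Y\le\varepsilon k_m$. Therefore
$$\sum_{m\in J}\min\{k_m,r_m\}\le t+\varepsilon\,k(J).$$
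By symmetry the same holds for $l_m$, and (\ref{eq-split}) gives
$$k(J)\le n(J)+2t+2\varepsilon\,k(J).$$
As $n(J)\le t$ and $\varepsilon\le1/4$, we get $k(J)\le6t$. Substituting this
in the right-hand side gives the second bound.
\end{proof}

The iterated logarithm appears because one application of
Lemma~\ref{lem-class} covers an exponentially long range of values of $g_m$.

\begin{prop}\label{prop-cover}
Let $c>0$ and $C\ge1$ satisfy $C\ge4c\,(3+\log_2C)$. Assume that
$R_m\le c\,k_m\log_2(2g_m)$ for all $m\in I$. Then, for every integer $h\ge0$,
$$k\big(\{m\in I: g_m<CT_h^2\}\big)\ \le\ (2h+3C+7)\,t.$$
\end{prop}
\begin{proof}
We start with $J=\{m:g_m<C\}$. For $m\in J$,
$$|Z_m|\le\big(C+2c\log_2(2C)\big)\,k_m\le\tfrac32\,C\,k_m.$$
Choose a minimal $J'\subset J$ with $\bigcup_{m\in J'}Z_m=\bigcup_{m\in J}Z_m$.
Among three intervals with a common point, one lies in the union of the other
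two. So no point lies in three of the $Z_m$ with $m\in J'$, and
$\sum_{m\in J'}(k_m+1)\le2(t+1)$. Since each $k_m\le t$, this gives
$k(J')\le2t$. Hence
$$k(J)\le\sum_{m\in J}|E_m|\le\sum_{m\in J'}|Z_m|\le3Ct.$$

Next, for $0\le i<h$, let $J_i=\{m:CT_i^2\le g_m<CT_{i+1}^2\}$. For $m\in J_i$,
$$R_m/k_m\le c\,(1+\log_2C+2T_i)\le c\,(3+\log_2C)\,T_i\le CT_i/4.$$
Lemma~\ref{lem-class}, with $Y=CT_i^2$ and $\varepsilon=1/(4T_i)$, gives
$k(J_i)\le n(J_i)+(2+3/T_i)\,t$. We add these bounds, using
$\sum_in(J_i)\le t$ and $\sum_i1/T_i\le2$.
\end{proof}

\section{Local fields}\label{sec-local}

Let $A$ be the ring of integers of $K$ and let $\pi$ be a uniformizer. On $\Qp$
we have $v=e\,v_p$. Set $\rho=\lfloor e/(p-1)\rfloor+1$ and $U=1+\pi^\rho A$,
a subgroup of index $\kappa$ in $A^\ast$. We use Newton polygons and the
following standard facts, see \cite[Chs.~5 and~6]{Robert}.
\begin{itemize}
\item The map $z\mapsto\exp(\pi^\rho z)$ is a bijection from $A$ onto $U$,
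given by a convergent power series whose derivative does not vanish.
\item (Strassman) Let $\sum\varphi_nz^n\in K[[z]]$ be non-zero, with
$\varphi_n\to0$. Its number of zeros in $A$, counted with multiplicities, is at
most the largest $n$ for which $v(\varphi_n)$ is minimal.
\item $v(n!)=e\,(n-\sigma(n))/(p-1)$, where $\sigma(n)$ is the sum of the
digits of $n$ in base $p$.
\end{itemize}

In this section $f=\sum_{\alpha\in S}a_\alpha x^\alpha\in K[x]$ is fixed, with
all $a_\alpha\ne0$ and $2\le\#S\le t+1$.

\begin{defn}\label{def-index}
For $r\in K^\ast$ and $Q\in\Q[y]$, set
$$L_r(Q)=\sum_{\alpha\in S}a_\alpha r^\alpha\,Q(\alpha).$$
Let $\lambda(r)$ be the least $n\ge0$ for which $v(L_r(y^n))$ is minimal. For
$m\in\Z$, set
$$k_m=\max\{\lambda(r)\,:\,r\in K^\ast,\ v(r)=m\}.$$
\end{defn}

The numbers $L_r(y^n)$ are not all zero, because a Vandermonde determinant on
distinct points is non-zero. The form $L_r$ vanishes on the multiples of the
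monic polynomial $\prod_{\alpha\in S}(y-\alpha)\in\Z[y]$. So each $L_r(y^n)$ is
an integer combination of those with $n<\#S$. Thus $\lambda(r)$ is well
defined, and $k_m\le\#S-1\le t$.

\begin{lemma}\label{lem-index}
Let $r\in K^\ast$, $m=v(r)$ and $\lambda=\lambda(r)$.
\begin{description}
\item[(a)] If $Q\in\Z[y]$ is monic and $\deg Q<\lambda$, then the minimum of
$v(a_\alpha)+m\alpha+v(Q(\alpha))$ over $\alpha\in S$ is finite and is attained
at least twice.
\item[(b)] The polynomial $f$ has at least $\lambda$ roots of valuation $m$ in
$\overline K$, counted with multiplicities.
\item[(c)] The number of roots of $f$ in $rU$, counted with multiplicities, is
at most $\lambda+e(p-1)\log_2(1+\lambda)$. If $p>t+e$, it is at most $\lambda$.
\end{description}
\end{lemma}
\begin{proof}
Let $\psi=v(L_r(y^\lambda))$. For $P\in\Z[y]$, the definition of $\lambda$ gives
$v(L_r(P))>\psi$ if $\deg P<\lambda$, and $v(L_r(P))=\psi$ if $P$ is monic of
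degree $\lambda$.

\smallskip
\noindent{\bf (a)} We have
$$v(L_r(Q))>\psi=v\big(L_r(y^{\lambda-\deg Q}Q)\big)\ge
\min_{\alpha\in S}v\big(a_\alpha r^\alpha Q(\alpha)\big).$$
If the minimum were attained only once, it would equal $v(L_r(Q))$.

\smallskip
\noindent{\bf (b)} The coefficient of $z^n$ in $f(r(1+z))$ is
$L_r\big(y(y-1)\cdots(y-n+1)\big)/n!$. Its valuation equals $\psi-v(\lambda!)$
for $n=\lambda$, and is strictly larger for $n<\lambda$. By its Newton polygon,
this polynomial has at least $\lambda$ roots with $v(z)>0$.

\smallskip
\noindent{\bf (c)} The roots in $rU$ correspond, with their multiplicities, to
the zeros in $A$ of
$$f\big(r\exp(\pi^\rho z)\big)=\sum_{n\ge0}L_r(y^n)\,\frac{\pi^{\rho n}}{n!}\,z^n.$$
Their number is at most the largest index $n$ of a coefficient of minimal
valuation. Comparing that coefficient with the one of $z^\lambda$, and using
$v(L_r(y^n))\ge\psi$, we get
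\begin{equation}\label{eq-n}
\rho n-v(n!)\le\rho\lambda-v(\lambda!).
\end{equation}
This can be rewritten as
$\big(\rho(p-1)-e\big)(n-\lambda)\le e\,\big(\sigma(\lambda)-\sigma(n)\big)$.
Since $\rho(p-1)-e\ge1$, we obtain $n\le\lambda+e\,\sigma(\lambda)$. The
integer $\lambda$ has at most $\log_2(1+\lambda)$ non-zero digits, which proves
the first bound.

Now let $p>t+e$. Then $e<p-1$, $\rho=1$ and $v(\lambda!)=0$. If $n\ge p$, then
$$n-v(n!)\ge n-e\,\frac{n-1}{p-1}\ge p-e>t\ge\lambda,$$
which contradicts (\ref{eq-n}). So $n<p$, and (\ref{eq-n}) says that
$n\le\lambda$.
\end{proof}

By Lemma~\ref{lem-index}{\bf (c)}, our task is to bound $\sum_mk_m$. The first
bound ignores the size of the exponents.

\begin{prop}\label{prop-quad}
For $1\le k\le t$, at most $t+1-k$ integers $m$ satisfy $k_m\ge k$. In
particular, at most $t$ of the $k_m$ are non-zero, and
$\sum_mk_m\le t(t+1)/2$.
\end{prop}
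\begin{proof}
We may assume that $k<\#S$. Let $Q$ be the product of $y-\alpha$ over $k-1$
distinct elements $\alpha$ of $S$. The polynomial
$\sum_\alpha a_\alpha Q(\alpha)x^\alpha$ has at most $t+2-k$ terms, so its
Newton polygon has at most $t+1-k$ slopes. By Lemma~\ref{lem-index}{\bf (a)},
$-m$ is one of them whenever $k_m\ge k$. Summing over $k$ gives the last claim.
\end{proof}

We now build an admissible family on $S$. For $s\in\R$, let $b(s)$ be the least
$\alpha\in S$ that minimizes $v(a_\alpha)+s\alpha$. The function $b$ is
non-increasing, so the intervals
$$E_m=\big[\,b(m+\tfrac12),\ b(m-\tfrac12)\,\big]\qquad(m\in\Z)$$
have pairwise disjoint interiors. For $\alpha\in S$, set
$$H_m(\alpha)=v(a_\alpha)+m\alpha-\min_{\beta\in S}\big(v(a_\beta)+m\beta\big)\ \ge\ 0.$$
If $\beta=b(m-\frac12)$, the choice of $\beta$ gives
$H_m(\alpha)-H_m(\beta)\ge(\alpha-\beta)/2$. If $\beta=b(m+\frac12)$, it gives
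$H_m(\alpha)-H_m(\beta)\ge(\beta-\alpha)/2$. Hence
\begin{equation}\label{eq-height}
H_m(\alpha)\ge\tfrac12\dist(\alpha,E_m)\qquad\mbox{for all }\alpha\in S.
\end{equation}
In particular, if the Newton polygon of $f$ has a segment of slope $-m$, then
this segment lies over $E_m$. Its horizontal length is the number of roots of
valuation $m$ in $\overline K$. So Lemma~\ref{lem-index}{\bf (b)} gives
$k_m\le|E_m|$.

\begin{lemma}\label{lem-local}
Let $I=\{m\in\Z:k_m\ge1\}$. For $m\in I$, set $g_m=|E_m|/k_m$ and
$$R_m=k_m\min\big\{20\,e^2\log_2(2g_m),\ 2X(f)\big\}.$$
Then the family $(E_m,k_m,R_m)_{m\in I}$ is admissible on $S$.
\end{lemma}
\begin{proof}
Only the last condition of Definition~\ref{def-adm} remains to be checked.
Suppose that $\#(S\cap Z_m)\le k_m$ for some $m\in I$. Choose $\beta\in S$ with
$H_m(\beta)=0$. It lies in $E_m$ by (\ref{eq-height}), so the polynomial
$$Q(y)=\prod_{\gamma\in S\cap Z_m,\ \gamma\ne\beta}(y-\gamma)$$
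has degree less than $k_m$. By Lemma~\ref{lem-index}{\bf (a)}, there is
$\alpha\in S$ with $\alpha\ne\beta$ and
$$H_m(\alpha)+v(Q(\alpha))\le v(Q(\beta))<\infty.$$
Then $Q(\alpha)\ne0$, so $\alpha\notin Z_m$. Since $v(Q(\alpha))\ge0$,
Inequality~(\ref{eq-height}) gives
\begin{equation}\label{eq-contr}
v(Q(\beta))\ge H_m(\alpha)>R_m/2.
\end{equation}

We now bound $v(Q(\beta))$ from above in two ways. First,
$v(Q(\beta))\le k_mX(f)$. Second, let $D=|Z_m|\ge k_m$. The interval $Z_m$
contains $\beta$, and at most $D/p^n$ other integers congruent to $\beta$
modulo $p^n$. Therefore
$$v(Q(\beta))\le e\sum_{n\ge1}\min\{k_m,D/2^n\}
\le e\,k_m\big(2+\log_2(D/k_m)\big),$$
as one sees by splitting the sum at $n=\lfloor\log_2(D/k_m)\rfloor$. We have
$D/k_m\le g_m+40\,e^2\log_2(2g_m)\le81\,e^2g_m$, and so
$$2+\log_2(D/k_m)\le9+2\log_2e+\log_2g_m\le10\,e\log_2(2g_m).$$
The two bounds together give $v(Q(\beta))\le R_m/2$, which
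contradicts~(\ref{eq-contr}).
\end{proof}

\begin{prop}\label{prop-logstar}
With $\delta$ as in Theorem~\ref{thm-upper},
$$\sum_{m\in\Z}k_m\le(2\log^*\delta+4000\,e^3)\,t.$$
\end{prop}
\begin{proof}
Let $h=\log^*\delta$, $c=20\,e^2$ and $C=1200\,e^3$. Then
$C\ge4c\,(3+\log_2C)$, because $3+\log_2C<14+3\log_2e\le15\,e$. Set $Y=CT_h^2$,
so that $Y\ge C\delta$. By Lemma~\ref{lem-local} and
Proposition~\ref{prop-cover}, the indices $m\in I$ with $g_m<Y$ contribute at
most $(2h+3C+7)\,t$. Since $3C+13\le4000\,e^3$, it is enough to prove that
$k(J)\le6t$ for $J=\{m\in I:g_m\ge Y\}$. There are three cases.
\begin{itemize}
\item If $\delta=d/t$, then $k(J)\le\sum_{m\in J}|E_m|/Y\le d/Y\le t$.
\item Let $\delta=V(f)/t$. By the definition of $b$, both $b(\frac12)-\min S$
and $\max S-b(-\frac12)$ are at most $2V(f)$. So $\sum_{m\ne0}|E_m|\le4V(f)$,
and $k(J)\le k_0+4V(f)/Y\le2t$.
\item If $\delta=X(f)$, then $R_m\le2\delta k_m\le Yk_m/4$ for all $m\in J$, and
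Lemma~\ref{lem-class} gives $k(J)\le6t$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-upper}]
Propositions~\ref{prop-quad} and~\ref{prop-logstar} give $\sum_mk_m\le t\ell$.
The elements of $K^\ast$ of valuation $m$ form $\kappa$ cosets of $U$. If
$p>t+e$, then $\kappa=q-1$, and each coset contains at most $k_m$ roots by
Lemma~\ref{lem-index}{\bf (c)}. This proves {\bf (a)}.

For arbitrary $p$, the same lemma gives
$$N\le\kappa\sum_{m}\big(k_m+e(p-1)\log_2(1+k_m)\big).$$
At most $t$ of the $k_m$ are non-zero, so
$\sum_m\log_2(1+k_m)\le t\log_2(1+\ell)$ by concavity. This proves {\bf (b)}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main} (upper bound)]
Monomials have no roots in $K^\ast$. For the other polynomials we apply
Theorem~\ref{thm-upper}{\bf (b)}. Since $\ell\ge1$ and $\delta\le d/t$, we have
$\log_2(1+\ell)\le\ell\le4000\,e^3\min\{t,1+\log^*(d/t)\}$.
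\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-nf}]
Embed $\overline L$ in $\overline{\Q}_2$. The field $\Q_2$ has only finitely
many extensions of degree at most $n$ in $\overline{\Q}_2$. Their compositum
$K$ depends only on $n$, and it contains every field $L(r)$ with
$[L(r):\Q]\le n$. So either there is no root to count, or $f\in K[x]$ and the
upper bound of Theorem~\ref{thm-main} applies.
\end{proof}

\section{Lower bounds}\label{sec-lower}

We first construct a polynomial with $n+1$ terms and $w\,n(n+1)/2$ roots, whose
degree is a tower of height about $n$. Fix $n\ge1$ and set
\begin{equation}\label{eq-exp}
a=2+v_p(w),\quad M=n+a,\quad \alpha_0=Mn^2+1,\quad
\alpha_{j+1}=\alpha_j+p^{w\alpha_j}.
\end{equation}
These exponents are chosen so that $p^{w\alpha_j}$ is $p$-adically very close
to $\alpha_{n+1}-\alpha_j$. The substitution $x\mapsto p^wx$ then acts on the
monomials $x^{\alpha_0},\dots,x^{\alpha_n}$ almost like a differential operator
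of order one, and each application of it costs only one root near $x=1$.

\begin{prop}\label{prop-block}
There is a polynomial $F_n\in\Q[x]$ with $n+1$ terms, non-zero constant term
and degree less than $w\alpha_n$, that has at least $w\,n(n+1)/2$ simple roots
in $K^\ast$.
\end{prop}
\begin{proof}
For $0\le j\le n$, set
$$y_j=\alpha_{n+1}-\alpha_j=\sum_{l=j}^np^{w\alpha_l},\qquad
\Delta_j=\prod_{0\le l\le n,\ l\ne j}(y_j-y_l).$$
For $l\ne j$ we have $v_p(y_j-y_l)=w\alpha_{\min\{j,l\}}$, so
$v_p(\Delta_j)\le nw\alpha_j$. Also
$y_j\equiv p^{w\alpha_j}\pmod{p^{w\alpha_{j+1}}}$. Since
$\alpha_j\ge\max\{4,n+1\}$, we have
$\alpha_{j+1}\ge2^{\alpha_j}\ge\alpha_j^2\ge(n+1)\alpha_j$. It follows that
\begin{equation}\label{eq-approx}
\frac{p^{wi\alpha_j}-y_j^{\,i}}{\Delta_j}\in p^{\alpha_0}\Zp
\qquad\mbox{for all integers }i\ge0.
\end{equation}

The divided difference $\sum_jy_j^{\,s}/\Delta_j$ equals $0$ for $0\le s<n$ and
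$1$ for $s=n$. For $s>n$ it is the complete homogeneous symmetric polynomial of
degree $s-n$ in $y_0,\dots,y_n$, and so it is divisible by $p^{\alpha_0}$.
Together with (\ref{eq-approx}), this shows that for every $Q\in\Z[y]$ and
$0\le i\le n$,
\begin{equation}\label{eq-coef}
\sum_{j=0}^n\frac{p^{wi\alpha_j}\,Q(y_j)}{\Delta_j}\ \equiv\
\mbox{coefficient of $y^{n-i}$ in $Q$}\pmod{p^{\alpha_0}\Zp}.
\end{equation}

Define
$$P(y)=\sum_{s=0}^np^{Ms^2}y^s,\qquad
G(x)=\sum_{j=0}^n\frac{P(y_j)}{\Delta_j}\,x^{\alpha_j}\ \in\ \Q[x].$$
The integers $P(y_j)$ are positive, so $G$ has $n+1$ terms. Fix $0\le i<n$, let
$k=n-i$, and consider the following series, which converges on $\Zp$:
$$\Phi(z)=\exp(\alpha_{n+1}p^az)\ G\big(p^{wi}\exp(-p^az)\big)
=\sum_{l\ge0}\varphi_lz^l.$$
Its coefficients are
$$\varphi_l=\frac{p^{al}}{l!}\ \sum_{j=0}^n
\frac{p^{wi\alpha_j}\,y_j^{\,l}\,P(y_j)}{\Delta_j}.$$
We apply (\ref{eq-coef}) to $Q=y^lP$. Since $p^{al}/l!\in\Zp$, we get, modulo
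$p^{\alpha_0}\Zp$,
$$\varphi_l\equiv\frac{p^{\,al+M(k-l)^2}}{l!}\quad\mbox{for }l\le k,\qquad
\varphi_l\equiv0\quad\mbox{for }l>k.$$
Let $\gamma_l=al+M(k-l)^2-v_p(l!)$. For $1\le l\le k$,
$$\gamma_{l-1}-\gamma_l=M\big(2(k-l)+1\big)-a+v_p(l).$$
These differences are positive because $M>a$. They decrease strictly with $l$
because $0\le v_p(l)<M$. Moreover $\gamma_0=Mk^2<\alpha_0$. Hence
$v_p(\varphi_l)=\gamma_l$ for $l\le k$, and $v_p(\varphi_l)\ge\alpha_0>\gamma_k$
for $l>k$. The Newton polygon of $\Phi$ therefore begins with $k$ segments of
length one, with distinct negative slopes. Each of them gives a simple zero of
$\Phi$ in $p\Zp$.

Thus, for each $0\le i<n$, the polynomial $G$ has $n-i$ simple roots of the form
$$p^{wi}\exp(-p^az)=\big(p^i\exp(-p^az/w)\big)^w,\qquad z\in\Zp.$$
The exponential on the right converges because $v_p(p^a/w)=2$. Each of these
$n(n+1)/2$ distinct roots has $w$ distinct $w$-th roots in $K^\ast$. So
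$F_n(x)=x^{-w\alpha_0}G(x^w)$ has the required properties.
\end{proof}

The next lemma joins two polynomials at no more cost than adding their degrees.

\begin{lemma}\label{lem-glue}
For $i=1,2$, let $f_i\in\Q[x]$ have $t_i+1$ terms, non-zero constant term,
degree $d_i\ge1$, and at least $N_i$ simple roots in $K^\ast$. Then some
$f\in\Q[x]$ has $t_1+t_2+1$ terms, non-zero constant term, degree $d_1+d_2$, and
at least $N_1+N_2$ simple roots in $K^\ast$.
\end{lemma}
\begin{proof}
We may assume that $f_1$ is monic and that $f_2(0)=1$. For a power
$\varepsilon$ of $p$, set
$$f(x)=f_1(x)+x^{d_1}\big(f_2(\varepsilon x)-1\big).$$
As $\varepsilon\to0$ in $K$, we have $f\to f_1$ and
$\varepsilon^{d_1}f(x/\varepsilon)\to x^{d_1}f_2(x)$, coefficient by
coefficient. By Hensel's lemma, simple roots in $K$ persist under small changes
of the coefficients. So for small $\varepsilon$, the polynomial $f$ has $N_1$
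simple roots close to those of $f_1$. It also has $N_2$ simple roots $r$ such
that $\varepsilon r$ is close to a non-zero root of $f_2$. The valuations of the
latter tend to $-\infty$, so the two sets are eventually disjoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
Let $u=2wp$. From (\ref{eq-exp}) we get $\alpha_{j+1}\le2^{u\alpha_j}$, and so
$2u\alpha_{j+1}\le2^{2u\alpha_j}$. Hence
$\log^*(2u\alpha_n)\le n+\log^*(2u\alpha_0)$. The number $2u\alpha_0$ is a
polynomial in $n$ whose coefficients depend only on $K$. So there is a positive
integer $c_K$ such that
$$\log^*(\deg F_n)\le n+\log^*n+c_K-1\qquad\mbox{for all }n\ge1.$$

Now let $n,t,d,s$ be as in the statement, and let $h=\log^*(d/t)$. For
$1\le n'\le n$ we have $\deg F_{n'}\le T_{h-1}<d/t$. Using
Lemma~\ref{lem-glue}, we join $(t-s)/n$ copies of $F_n$ and, if $s>0$, one copy
of $F_s$. There are at most $t$ pieces, so the result has degree at most $d$.
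It has $t+1$ terms, and its number of simple roots in $K^\ast$ is at least
$$\frac w2\,\big((t-s)(n+1)+s(s+1)\big)=\frac w2\,\big((n+1)\,t-s(n-s)\big).$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main} (lower bound)]
If $h$ exceeds a suitable constant depending on $K$, then
$n=\min\{t,\lfloor h/2\rfloor\}$ satisfies the hypotheses of
Theorem~\ref{thm-lower}. Since $s(n-s)\le nt/4$, we get
$B_1(t,d,K)\ge3nt/8$. For the remaining values of $h$ it is enough to have
$B_1(t,d,K)\ge t$, which is shown by $(x-1)(x-2)\cdots(x-t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tower}]
Here $w=p-1$. By Theorem~\ref{thm-upper}{\bf (a)}, $B_\m(t,d,\Qp)$ never
exceeds $(p-1)\,t(t+1)/2$, and $F_t$ has this many distinct roots. In
(\ref{eq-exp}), with $n=t$, we have $M=t+2\le p$, so
$p\alpha_0\le p^4\le p\up3$. Also
$p\alpha_{j+1}\le2p^{1+(p-1)\alpha_j}\le p^{\,p\alpha_j}$. Therefore
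$\deg F_t<p\alpha_t\le p\up(t+3)$.

For the other inequality we may assume that $t\ge2$. Let $f$ have at most $t+1$
terms and $(p-1)\,t(t+1)/2$ roots in $\Qp^\ast$, counted with multiplicities.
We use the notation of Section~\ref{sec-local}. By
Lemma~\ref{lem-index}{\bf (c)}, $\sum_mk_m\ge t(t+1)/2$, so
Proposition~\ref{prop-quad} is an equality for every $k$. Hence there are
integers $m\ne m'$ with $k_m=t$ and $k_{m'}=t-1$, and in particular $\#S=t+1$.

Apply Lemma~\ref{lem-index}{\bf (a)} at $m$ to the product of $y-\gamma$ over
all $\gamma\in S$ but two. Varying the two omitted exponents, we find that
$$v(a_\alpha)+m\alpha+\sum_{\gamma\in S,\ \gamma\ne\alpha}v(\alpha-\gamma)$$
does not depend on $\alpha\in S$. Now let $\alpha<\alpha'<\alpha''$ be
consecutive elements of $S$, and let $\mu=m'-m$. Apply the same lemma at $m'$ to
the product of $y-\gamma$ over the other $t-2$ elements of $S$. After
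subtracting a common constant, we see that the least of the three numbers
$$\mu\alpha+v(\alpha''-\alpha'),\qquad \mu\alpha'+v(\alpha''-\alpha),\qquad
\mu\alpha''+v(\alpha'-\alpha)$$
occurs at least twice.

If $\mu>0$, the last two numbers are at least $\mu\alpha'$, and so the first one
is too. Then $v(\alpha''-\alpha')\ge\alpha'-\alpha$, which gives
$\alpha''-\alpha'\ge p^{\,\alpha'-\alpha}$. If $\mu<0$, we get
$\alpha'-\alpha\ge p^{\,\alpha''-\alpha'}$ in the same way. The sign of $\mu$
does not depend on the triple. So, reading the $t$ gaps of $S$ in the
appropriate direction, each gap is at least $p$ raised to the previous one. The
first gap is at least $1$, and therefore $\deg f\ge p\up(t-1)$.
\end{proof}

\end{document}
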